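\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[T1]{fontenc}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\st}{\mathfrak{s}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\spa}{\mathfrak{sp}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\U}{{\rm U}}
\newcommand{\Sr}{{\rm S}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Bun}{{\rm Bun}}
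\newcommand{\Sph}{{\rm Sph}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\Nilp}{{\rm Nilp}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\pr}{{\rm pr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\ot}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\ve}{\varepsilon}
\newcommand{\lp}{(\!(t)\!)}
\newcommand{\ar}{[\![t]\!]}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
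\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Orthosymplectic Sugawara operators\\ and metaplectic Hecke eigensheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Beilinson--Drinfeld theorem for the Lie superalgebra $\osp_{1|2n}$.
Its vacuum module at the critical level is an eigenmodule for the metaplectic Satake
category, and the eigenvalue is the universal symplectic oper. On a curve of genus $g\geq 2$,
the equations defined by the Segal--Sugawara vectors give an explicit holonomic
metaplectic Hecke eigensheaf for every symplectic oper. Its characteristic cycle is
$2^{2n(g-1)}$ times the global nilpotent cone.
\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra over $\CC$. The theorem of Feigin and Frenkel \cite{ff}
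identifies the centre of the affine vertex algebra of $\g$ at the critical level with the
algebra of functions on opers for the Langlands dual Lie algebra. Its meaning for the Langlands
correspondence was found by Beilinson and Drinfeld \cite{bd}. They proved that the vacuum module
is a Hecke eigenmodule whose eigenvalue is the universal oper. They deduced that the
quantum Hitchin system, defined by the Segal--Sugawara vectors, yields a Hecke eigensheaf
for every oper on a projective curve.

For the Lie superalgebras $\osp_{M|2n}$, explicit Segal--Sugawara vectors $\Phi_m$ were
constructed by Molev and Nurcombe \cite{mn}. Their Harish-Chandra images were calculated in
\cite{mnr}, and Wang and Xu \cite{wx} proved that $\Phi_2,\Phi_4,\dots,\Phi_{2n}$ freely
generate the centre as a differential algebra when $M=1$. The critical level for $\osp_{1|2}$
had been studied in \cite{a} and \cite[Sec.~7]{fle}. This leaves the question of which Langlands
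correspondence, if any, these vectors produce.

In this paper we show that for $\osp_{1|2n}$ it is the correspondence for the
{\em metaplectic group}. The critical level restricts to the half-integral level $-n-\frac12$
on the even part $\spa_{2n}$. This is the twisting of the stack of metaplectic bundles, for which
Lysenko \cite{l} proved a Satake equivalence with the dual group $\Sp_{2n}$ and constructed one
eigensheaf, the theta-sheaf. The global metaplectic conjectures are discussed in
\cite{l2}, \cite{gl} and \cite{bfkt}, and recent progress in the Betti setting was made
in \cite{bo} and \cite{p}. Away from the critical level, a role for $\osp_{1|2n}$ in quantum
Langlands duality was proposed by Frenkel and Gaiotto \cite{fgt}; see also \cite{cgl}.

Our main results are Theorems~\ref{thm:loc} and \ref{thm:glob}. The first says that the
vacuum module is a metaplectic Hecke eigenmodule. The second attaches an explicit metaplectic
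Hecke eigensheaf to each $\Sp_{2n}$-oper, for all $n$, and gives its characteristic cycle.
On the way we prove a super version of a theorem of Frenkel and Gaitsgory \cite{fg1},
which shows in particular that all central quotients of the vacuum module are simple
(Theorem~\ref{thm:eq}). The restriction to $M=1$ is essential, since Theorem~\ref{thm:loc}
fails for odd $M\geq3$; see Remark~\ref{rem:M}.

The passage from the local to the global theorem follows the plan of \cite{bd}, but
there are two obstacles. Locally, the odd currents prevent a direct use of the known vanishing
theorems on the affine Grassmannian. We obtain the vanishing from the self-adjointness
of convolution and the Hilbert syzygy theorem. Globally, bundles can have odd infinitesimal
automorphisms, so that the complex which computes the localisation is unbounded. We treat it
with a filtration in which odd currents count half as much as even ones. The classical limit
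then becomes a module over an exterior algebra, and we prove that this module is free.

\section{Hecke eigenmodules and eigensheaves}

\subsection{Lie superalgebra}

From now on $\g=\osp_{1|2n}=\g_0\oplus\g_1$ with $n\geq1$, so that $\g_0=\spa_{2n}$ and
$\g_1=\CC^{2n}$. The bracket $\Sr^2\g_1\to\g_0$ is an isomorphism. Hence, over any
extension of $\CC$,
\begin{equation}\label{aniso}
[x,x]\ne0\qquad\text{for all nonzero }x\in\g_1.
\end{equation}
Fix the standard decomposition $\g=\n_-\oplus\h\oplus\n_+$. The even roots are
$\pm\ve_i\pm\ve_j$ and $\pm2\ve_i$, and the odd roots are $\pm\ve_i$. The roots other than
$\pm2\ve_i$ form a system $\Delta$ of type $B_n$, with the Weyl group $W$ and
$\rho=(n-\frac12,\dots,\frac12)$. We identify $\h$ with $\h^*$ by taking the $\ve_i$ to be
orthonormal. Finite-dimensional $\g$-modules are semisimple, and the Casimir element is nonzero on
every nontrivial simple one; see \cite{mu}.

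Let $\ka$ be $-\frac12$ times the Killing form of $\g$. On $\g_0$ it equals
$-(n+\frac12)$ times the trace form of $\CC^{2n}$. The Lie superalgebra
$\wh\g=\g\lp\oplus\CC\mathbf 1$ has the bracket
\[
[xt^r,yt^s]=[x,y]\,t^{r+s}+r\,\delta_{r,-s}\,\ka(x,y)\,\mathbf 1 .
\]
All $\wh\g$-modules are smooth, with $\mathbf1$ acting as the identity. Set $G=\Sp_{2n}$ and
$K=G\ar$. A module is {\em spherical} if the action of $\g_0\ar$ integrates to $K$.
We do not include a parity in the structure of a module. When one is needed on a spherical module, it
is given by the action of $-1\in G$.

\subsection{Vacuum module}

Let $V\cong\U(t^{-1}\g[t^{-1}])$ be the vacuum module and let $\z=V^{\g[t]}$ be the centre of this
vertex algebra. The Lie algebra $\df=\CC\ar\partial_t$ acts on $\wh\g$, $V$ and $\z$.
Set $L_m=-t^{m+1}\partial_t$ and $\tau=L_{-1}$. The eigenvalues of $L_0$ are called degrees,
and $\z_+$ is the ideal of elements of positive degree.
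By \cite[Theorem~2.1]{mn}, the centre contains elements of degree $2k$ of the form
\begin{equation}\label{phi}
\Phi_{2k}=\str H^{(2k)}F[-1]_1\dots F[-1]_{2k}+\text{terms with fewer factors},
\end{equation}
where $F[-1]$ is the matrix of generators of $\g t^{-1}$ and $H^{(2k)}$ is the symmetriser.
The element $\Phi_2$ is a nonzero multiple of the Sugawara vector.

The Fourier modes $a_{(r)}$ of $a\in\z$, the {\em Sugawara operators}, act on every
$\wh\g$-module by endomorphisms. A module is {\em regular} if $a_{(r)}$ acts by zero for all
$a\in\z$ and $r\geq0$. The algebra $\z$ then acts by the operators $a_{(-1)}$.
For a $\z$-module $N$ we set $V(N)=N\ot_\z V$.

\subsection{Opers and convolution}\label{sec:op}

Let $\check G$ be a second copy of $\Sp_{2n}$ and let $E$ be its vector representation.
Given a square root of the canonical bundle $\Omega$, a $\check G$-oper on a curve or on the formal
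disc $D$ is a formally self-adjoint operator
\begin{equation}\label{oper}
\Lc=\partial^{2n}+u_2\,\partial^{2n-2}+u_3\,\partial^{2n-3}+\dots+u_{2n}:
\ \Omega^{1/2-n}\to\Omega^{1/2+n};
\end{equation}
see \cite{bd2}. The algebra $\Fun\Op(D)$ is freely generated by the derivatives of
$u_2,u_4,\dots,u_{2n}$. The universal oper defines a tensor functor $U\mapsto\Ec_U$
from $\Rep\check G$ to free $\df$-equivariant modules over this algebra. The module $\Ec_E$ has
a basis $\psi,\tau\psi,\dots,\tau^{2n-1}\psi$, where
\begin{equation}\label{psi}
\Lc(\tau)\,\psi=0,\qquad L_0\psi=(\tfrac12-n)\psi,\qquad L_m\psi=0\quad(m>0).
\end{equation}

Let $\Gr=G\lp/K$. We consider $D$-modules on $\Gr$ twisted by the level $\ka$. Up to an integral
power of the determinant bundle, this is the twisting by its square root. Let $\Sph$ be the
category of $K$-equivariant coherent twisted $D$-modules with finite-dimensional support.
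The metaplectic Satake equivalence \cite{l}, \cite{fl}, \cite{r}, combined with the
Riemann--Hilbert correspondence, is a monoidal equivalence
\[
\Rep\check G\to\Sph,\qquad U\mapsto\Sc_U .
\]
The object $\Ac=\Sc_E$ is the intermediate extension from the orbit $\Gr^\la$ of $t^\la$, where
$\la=\ve_1$.

For a spherical module $M$, the action of $\wh\g_0$ defines a twisted flat connection on the
sheaf $\wt M=G\lp\times^KM$ on $\Gr$. An element $x\in\wh\g$ acts on $\wt M$ by the horizontal
endomorphism equal to $\Ad_{\gamma}^{-1}x$ at the point $\gamma K$. The {\em convolution} of $M$ with
a twisted $D$-module $\Fc$ is the complex of $\wh\g$-modules
\begin{equation}\label{conv}
\Fc*M=R\Gamma_{\rm dR}(\Gr,\Fc\ot\wt M).
\end{equation}
If $\df$ acts compatibly on $M$, then the same formula defines an action of $\df\ltimes\wh\g$,
which is functorial in $\Fc$.

\subsection{Localisation}

Let $X$ be a smooth connected projective curve of genus $g\geq2$ with a fixed $\Omega^{1/2}$, and let
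$\Bun$ be the stack of $G$-bundles on $X$. Let $Y$ be the scheme which classifies a point $x\in X$,
a formal coordinate $t$ at $x$ with a choice of $dt^{1/2}$, a $G$-bundle $P$ and a trivialisation of
$P$ on the disc at $x$. It is a torsor over $X\times\Bun$ for a connected group scheme, and
$G\lp$ acts on it by regluing.

Let $\of=\of_0\oplus\of_1$ be the sheaf of Lie superalgebras on $Y$ with the fibres
$\Gamma(X\setminus x,\g_P)\subset\g\lp$. The central extension splits over $\of$ by the residue
theorem, and the splitting is unique since $\of$ is perfect. The Lie algebra $\df\ltimes\g_0\lp$
acts transitively on $Y$ with the stabiliser $\of_0$. Therefore, for a spherical module $M$ with a
compatible action of $\df$, the sheaf of coinvariants
\[
\Loc M=H_0(\of;\Oc_Y\ot M)
\]
is a twisted $D$-module. It is a quotient of the usual localisation of the $\wh\g_0$-module $M$
\cite[Ch.~18]{fbz}, and it descends to $X\times\Bun$ when $L_0$ defines a $\frac12\ZZ$-grading
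which is bounded below. Coinvariants are unchanged by the insertion of a vacuum module at another point,
so that
\[
\Loc V=\Oc_X\boxtimes\Dc
\]
for a twisted $D$-module $\Dc$ on $\Bun$. Informally, $\Dc$ is the restriction to $\Bun$ of
the sheaf of critically twisted differential operators on the moduli of ${\rm OSp}_{1|2n}$-bundles.
Twisted $D$-modules on $\Bun$ at this level are the genuine $D$-modules on the stack of metaplectic
bundles of \cite{l}.

Let $a:Y\times\Gr\to X\times\Bun$ take $(y,\gamma K)$ to the image of $y\gamma$, and let $\pr$ be
the projection to $Y$. The {\em Hecke functor} ${\rm H}_U$ takes a twisted $D$-module $\Nc$ on
$X\times\Bun$ to the complex whose pull-back to $Y$ is $\pr_*(\Sc_U\ot a^*\Nc)$.

\subsection{Main results}

\begin{theorem}\label{thm:eq}
The functor $N\mapsto V(N)$ is an equivalence between $\z$-modules and regular spherical
$\wh\g$-modules, with the inverse $M\mapsto M^{\g[t]}$. In particular, the quotient of $V$ by any
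character of $\z$ is simple.
\end{theorem}

\begin{theorem}\label{thm:loc}
There is a $\df$-equivariant algebra isomorphism $\Fun\Op(D)\cong\z$ with the following property.
For every $U\in\Rep\check G$, the complex $\Sc_U*V$ has cohomology only in degree zero, and
\[
\Sc_U*V\cong\Ec_U\ot_\z V
\]
as modules over $\df\ltimes\wh\g$. These isomorphisms are natural in $U$ and compatible with
tensor products.
\end{theorem}

It follows that the Sugawara operators define an action of $R=\Fun\Op(X)$ on $\Dc$; see
Sec.~\ref{sec:cc}. For an oper $\chi$ on $X$ set $\Dc_\chi=\Dc\ot_R\CC_\chi$, and let $U_\chi$ be the
local system associated with $\chi$ and $U$. Denote by $\Nilp\subset T^*\Bun$ the scheme-theoretic zero
fibre of the Hitchin map.

\begin{theorem}\label{thm:glob}
The module $\Dc$ is flat over $R$, and the following hold for every oper $\chi$.
\begin{itemize}
\item[\rm(i)] $\Dc_\chi$ is nonzero and holonomic, with the characteristic cycle
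$2^{2n(g-1)}\,[\Nilp]$.
\item[\rm(ii)] $\Dc_\chi$ is a Hecke eigensheaf with the eigenvalue $\chi$. That is, there are
isomorphisms
\[
{\rm H}_U(\Oc_X\boxtimes\Dc_\chi)\cong U_\chi\boxtimes\Dc_\chi ,
\]
natural in $U$ and compatible with tensor products.
\end{itemize}
\end{theorem}

The Hitchin base is $\bigoplus_{k=1}^nH^0(X,\Omega^{2k})$. Part (i) and the B\'ezout theorem
give the following.

\begin{corollary}
On the locus of bundles without nonzero nilpotent Higgs fields, $\Dc_\chi$ is a twisted local
system of rank $2^{2n(g-1)}\prod_{k=1}^n(2k)^{(4k-1)(g-1)}$.
\end{corollary}

The three theorems are proved in Secs~\ref{sec:reg}, \ref{sec:conv} and \ref{sec:glob}, respectively.

\section{Regular spherical modules}\label{sec:reg}

\subsection{Two filtrations}\label{sec:filt}

The following consequence of the Poincar\'e--Birkhoff--Witt theorem will be used twice.

\begin{lemma}\label{lem:mackey}
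Let $\bb$ and $\cf$ be subalgebras of a Lie superalgebra $\af$. The $\bb$-module
$\U(\af)/\U(\af)\cf$ has an exhaustive increasing filtration whose quotients are induced from the
$\bb\cap\cf$-modules $\Sr^k\big(\af/(\bb+\cf)\big)$, $k\geq0$.
\end{lemma}

\begin{proof}
Take the $\bb$-submodules generated by the products of at most $k$ elements of $\af$.
\end{proof}

For a Lie superalgebra $\af$, filter $\U(\af)$ by giving {\em order} $2$ to $\af_0$ and order $1$
to $\af_1$. Then $\gr\U(\af)=\U(\ol\af)$, where $\ol\af$ is obtained from $\af$ by keeping the bracket
of two odd elements and making $\af_0$ central. We give $V$ the induced filtration. The space $\gr V$ is
a free module over
\[
J=\Sr\big(\g_0\lp/\g_0\ar\big),
\]
the algebra of functions of $\phi\in\g_0^*\ar\,dt$. Filtering it further by the number of odd
factors, we get $J\ot\Lambda(\g_1\lp/\g_1\ar)$. An element $\xi\in\g_1\ar$ acts on this
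space by contraction with the linear form $\eta\mapsto{\rm Res}\,\langle\phi,[\xi,\eta]\rangle$.

The first part of the next proposition is due to Wang and Xu \cite{wx}. We include a short proof,
since we need the symbols for the above filtration.

\begin{proposition}\label{prop:free}
The algebra $\z$ is freely generated by $\tau^r\Phi_{2k}$ with $1\leq k\leq n$ and $r\geq0$.
Moreover, $V$ is a free graded $\z$-module.
\end{proposition}

\begin{proof}
If $\phi(0)$ is an invertible matrix, then the above linear forms have no common kernel. So the symbol of an
element of $\z$ lies in $J$, and hence in $J^{\g_0[t]}$. This algebra is freely generated by
the elements $\tau^rp_k$, where $p_k$ is the coefficient of degree $2k$ of the characteristic
polynomial, and $J$ is free over it \cite{ef}. By \eqref{phi}, the symbol of $\tau^r\Phi_{2k}$ is a
nonzero multiple of $\tau^rp_k$. Thus $\gr\z=J^{\g_0[t]}$, and $\gr V$ is free over $\gr\z$.
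Both claims follow.
\end{proof}

\subsection{The simple quotient}

Let $V^\vee$ be the contragredient module. It is the graded dual of $V$, with $xt^r$ acting as minus
the supertranspose of $xt^{-r}$. If $a\in V$ is even of degree $d>0$, then the operators
\begin{equation}\label{transp}
a_{(-1)}\qquad\text{and}\qquad(-1)^d\sum_{j=0}^d\frac1{j!}\,(L_1^ja)_{(2d-j-1)}
\end{equation}
are transposes of each other, at any level \cite[Sec.~5.2]{fhl}. Only nonnegative modes occur in the
second expression.

\begin{proposition}\label{prop:simple}
The module $\ol V=V/\z_+V$ has no nonzero proper graded submodules.
\end{proposition}

\begin{proof}
Let $V_\epsilon$ be the vacuum module over $\CC[\![\epsilon]\!]$ at the level $(1+\epsilon)\ka$.
The $i$-th term $V^i$ of the Jantzen filtration is the image in $V$ of the preimage of
$\epsilon^iV_\epsilon^\vee$ under the canonical map $V_\epsilon\to V_\epsilon^\vee$. In particular,
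$V^1$ is the maximal proper graded submodule. By \eqref{transp}, the operator $a_{(-1)}$ vanishes on
$V^\vee$ for $a\in\z_+$. Its lift to $V^\vee_\epsilon$ is therefore divisible by $\epsilon$, and so
\begin{equation}\label{incl}
\z_+^iV\subset V^i .
\end{equation}

We now use the determinant formula of Gorelik and Kac for vacuum modules \cite{gk}. Let $q$ record the
degree and let $\Pi=\sum_{w\in W}\sgn(w)\,e^{w\rho-\rho}$ be the Weyl denominator of $\g$.
At the critical level their formula gives
\[
\sum_{i\geq1}\ch V^i=\frac{\ch V}{\Pi}\sum_{w,\beta,r,m}
\sgn(w)\,(-1)^{(r-1)p(\beta)}\,\dim\g_\beta\ e^{w\rho-r\beta-\rho}\,q^{mr}.
\]
Here $w\in W$, $r,m\geq1$, and $\beta$ is a root or zero, of parity $p(\beta)$, subject to
$|w\rho-r\beta|=|\rho|$.

The terms with $\beta=0$ add up to $n\,\Pi\sum q^{mr}$. For $\beta\ne0$ the condition reads
$r=2(w\rho,\beta)/(\beta,\beta)$. This number is not an integer for $\beta=\pm2\ve_i$, and it is odd for
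$\beta=\pm\ve_i$. So $\beta=w\alpha$ with $\alpha\in\Delta_+$, and we have $r=(\rho,\alpha^\vee)$ and
$w\rho-r\beta=ws_\alpha\rho$. For fixed $\alpha$ and $m$, the sum over $w$ is $-\Pi\,q^{mr}$.
The exponents of $\Delta$ are $1,3,\dots,2n-1$, so the number of roots $\alpha$ with
$(\rho,\alpha^\vee)=r$ is the number of $k\leq n$ with $2k>r$. Hence
\[
\sum_{i\geq1}\ch V^i=\ch V\ \sum_{k=1}^n\ \sum_{r\geq2k}\frac{q^r}{1-q^r}.
\]
By Proposition~\ref{prop:free}, the right hand side equals $\sum_{i\geq1}\ch\z_+^iV$. Thus all
inclusions \eqref{incl} are equalities, and $V^1=\z_+V$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:eq}}

The action of $\g[t]$ defines a map $V/\z\to V\ot\g[t]^\vee$, where $\g[t]^\vee$ is the graded dual.
It is a map of free graded $\z$-modules which are bounded below. By Proposition~\ref{prop:simple}
it is injective modulo $\z_+$, and so it is split injective. Therefore $V(N)^{\g[t]}=N$ for every $N$,
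and the exact functor $N\mapsto V(N)$ is fully faithful. It remains to show that every regular
spherical module $M$ is generated by $M^{\g[t]}$. Indeed, $M$ is then the cokernel of a map between
direct sums of copies of $V$, so it lies in the essential image.

Suppose first that $M$ is $\ZZ$-graded and bounded below, with the lowest component $M_i$. This
component is killed by $t\g[t]$, and $(\Phi_2)_{(1)}$ acts on it as a nonzero multiple of the Casimir
element. By regularity, $M_i\subset M^{\g[t]}$. The projection $M\to M_i$ is thus
$\g[t^{-1}]$-invariant, and it defines a homomorphism $M\to M_i\ot V^\vee$. By \eqref{transp}, a vector of $V^\vee$ killed by
the nonnegative modes of $\z$ vanishes on $\z_+V$. So we get a homomorphism
\[
\sigma:M\to M_i\ot\ol V^{\,\vee}
\]
which is bijective in degree $i$. By Proposition~\ref{prop:simple}, its restriction to any submodule
containing $M_i$ is surjective.

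We claim that homogeneous invariants lift along a graded surjection $\pi:M\to M'$. Let $v\in M'$ be
an invariant of degree $j$. We may assume that $v$ generates $M'$. If $i<j$, then $\ker\pi\supset M_i$,
so that $M=\ker\pi+\ker\sigma$. We can then replace $M$ by $\ker\sigma$, which increases $i$. After
finitely many steps we have $i=j$, and any lift of $v$ to $M_j$ is invariant. Now take $M'$ to be
the quotient of $M$ by the submodule generated by $M^{\g[t]}$. By the claim, it has no lowest
component, and so it is zero.

In general, each vector of $M$ lies in a finite-dimensional $\g[t]$-submodule $N$. By integrability,
$t\g[t]$ acts nilpotently on $N$. So $N$ is a quotient of the graded module
$\U(\g[t])\ot_{\U(\g)}N$ truncated in a sufficiently large degree. Induce the truncation to $\wh\g$
and take the largest regular quotient. This presents $M$ as a sum of images of graded modules of the
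kind already considered, and completes the proof.

\section{Convolution with the vacuum module}\label{sec:conv}

\subsection{General properties}

The group $G\lp$ acts on $\wh\g$, and its Lie algebra acts by inner derivations. Hence the category
of $\wh\g$-modules carries a Harish-Chandra action of $G\lp$ at the level $\ka$. The formalism of
convolution for such categories is developed in \cite[Secs~20--22]{fg2}; see also \cite[Sec.~7]{bd}.
We need the following properties.
\begin{itemize}
\item[(a)] Formula \eqref{conv} defines an action of the monoidal category $\Sph$ on the bounded
$K$-equivariant derived category, whose heart is the category of spherical modules. Each functor
$\Fc*{}$ has finite amplitude, and its cohomology commutes with filtered colimits. Since $\Ac$ is
self-dual, the functor $\Psi=\Ac*{}$ is adjoint to itself.
\item[(b)] A Sugawara operator on $H^i(\Fc*M)$ is induced by the same operator on $M$. Indeed,
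these operators commute with $\wh\g_0$, so they are fixed by the connected group $G\lp$.
In particular, the cohomology of $\Fc*M$ is regular if $M$ is regular.
\item[(c)] $H^i(\Fc*V)=0$ for $i<0$ and $\Fc\in\Sph$. Indeed, by Lemma~\ref{lem:mackey} the
$\wh\g_0$-module $V$ is filtered by modules induced from representations $N$ of $K$. For such
a module, \eqref{conv} is the ordinary sheaf cohomology of $\Fc\ot(G\lp\times^KN)$.
\end{itemize}

\subsection{Euler characteristic}\label{sec:euler}

The orbit $\Gr^\la$ is the total space of $\Oc(2)$ over $\mathbb P^{2n-1}$. Its closure has one more
point, with a neighbourhood $\CC^{2n}/\{\pm1\}$ which meets $\Gr^\la$ in the complement of the zero
section. The determinant bundle is trivial on this neighbourhood, and on $\Gr^\la$ it is the pull-back
of $\Oc(2)$. Its square root $\Oc(1)$ corresponds to the nontrivial rank one local system on
$(\CC^{2n}\setminus0)/\{\pm1\}$. This local system has no cohomology. Hence $\Ac$ coincides with the
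full direct image from $\Gr^\la$.

The Iwahori orbits $X_\mu$ of the points $t^\mu$, for $\mu\in W\la=\{\pm\ve_i\}$, decompose $\Gr^\la$
into cells of dimensions $1,2,\dots,2n$. Let $\uf_\mu$ be the span of the positive affine root spaces
$\g_\alpha t^m$ with $\alpha$ even and $m<(\alpha,\mu)$. The group $\exp\uf_\mu$ acts simply
transitively on $X_\mu$. Let $V^\mu$ be the space $V$ with $\df\ltimes\wh\g$ acting through
$\Ad_{t^{\mu}}^{-1}$. Explicitly, for $x\in\g_\alpha$ and $h\in\h$,
\begin{equation}\label{flow}
xt^m\mapsto xt^{m-(\alpha,\mu)},\quad h\mapsto h-\ka(\mu,h),\quad
L_0\mapsto L_0-\mu+\tfrac12\ka(\mu,\mu),\quad\tau\mapsto\tau-\mu t^{-1}.
\end{equation}
Its generating vector $1_\mu$ has weight $(2n+1)\mu$ and degree $-n-\frac12$.

The de Rham complex of $\wt V$ on $X_\mu$ is the Chevalley complex of $\uf_\mu$ with coefficients in
$\Oc(X_\mu)\ot V^\mu$. Since $V^\mu$ is free over $\U(\uf_\mu)$, it has only the top cohomology, which is
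the space of coinvariants
\[
N_\mu=\big(\Omega^{\rm top}(X_\mu)\ot V^\mu\big)_{\uf_\mu}.
\]
Thus the cohomology of $\Ac*V$ is computed by a Cousin complex with the terms $N_\mu$ in the degrees
$2n-\dim X_\mu$. In particular, $H^0(\Ac*V)\subset N_\la$. Each $N_\mu$ is graded by $L_0$ and bounded
below, and its joint weight spaces for $\h$ and $L_0$ are finite-dimensional.

\begin{lemma}\label{lem:euler}
We have
$\ \sum_i(-1)^i\ch H^i(\Ac*V)=(q^{1/2-n}+q^{3/2-n}+\dots+q^{n-1/2})\,\ch V$.
\end{lemma}

\begin{proof}
The character of $N_\mu$ is obtained from the product formula for the character of $V^\mu$ by replacing
$1/(1-e^\beta)$ with $e^{-\beta}/(1-e^{-\beta})$ for each affine root $\beta$ of $\uf_\mu$. As rational
functions, these two factors differ by a sign. So $(-1)^{\dim X_\mu}\ch N_\mu=f_\mu\,\ch V$, where
$f_\mu$ is the ratio of the product formulas for $V^\mu$ and $V$, expanded in negative roots.
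With $x_i=e^{\ve_i}$, formulas \eqref{flow} give
\[
f_\la=x_1^{2n+1}q^{-n-1/2}\cdot\frac{1+x_1}{1+qx_1^{-1}}\cdot
\frac{(1-qx_1^{-2})(1-q^2x_1^{-2})}{(1-x_1^2)(1-q^{-1}x_1^2)}\cdot
\prod_{j>1,\,\pm}\frac{1-qx_1^{-1}x_j^{\mp1}}{1-x_1x_j^{\pm1}} .
\]
The two middle factors come from the roots $\ve_1$ and $2\ve_1$, and their product equals
$-qx_1^{-2}(1-qx_1^{-1})/(1-x_1)$. Using the action of $W$, we get
\[
f_\mu=q^{1/2-n}\prod_{\alpha\in\Delta,\ (\alpha,\mu)=1}\frac{1-qe^{-\alpha}}{1-e^{-\alpha}} .
\]
By Macdonald's identity \cite{ma}, the sum of these products over $\mu\in W\la$ is the ratio of the
Poincar\'e polynomials of types $B_n$ and $B_{n-1}$, which is $1+q+\dots+q^{2n-1}$.
\end{proof}

\subsection{Exactness}

\begin{proposition}\label{prop:exact}
We have $\Ac*V\cong V(Q)$ for a free graded $\z$-module $Q$ with one generator in each of the degrees
$\frac12-n,\frac32-n,\dots,n-\frac12$.
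\end{proposition}

\begin{proof}
By (c) and Lemma~\ref{lem:euler}, the top cohomology of $\Psi V$ lies in some degree $d\geq0$. By (b) and
Theorem~\ref{thm:eq}, it equals $V(Q)$ for a nonzero graded $\z$-module $Q$. Let $N$ be any $\z$-module.
Taking a free resolution of $N$, we see that $\Psi V(N)$ lies in degrees at most $d$ and that
\begin{equation}\label{top}
H^d\big(\Psi V(N)\big)=V(Q\ot_\z N).
\end{equation}
By adjunction,
\[
\Hom\big(V,\Psi V(N)[-e]\big)=\Hom\big(\Psi V,V(N)[-e]\big).
\]
The right hand side is zero for $e>d$ and equals $\Hom_\z(Q,N)$ for $e=d$. Every nonzero regular
spherical module has a nonzero invariant. So $\Psi V(N)$ lies in degrees at least $-d$, and
\begin{equation}\label{bottom}
H^{-d}\big(\Psi V(N)\big)^{\g[t]}=\Hom_\z(Q,N).
\end{equation}
The left hand side commutes with filtered colimits in $N$. Hence $Q$ is finitely presented, and so it is
defined over the subalgebra of $\z$ generated by a finite number $c$ of its free generators.

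The tensor power $N_m=Q^{\ot m}$ over $\z$ is nonzero. By the syzygy theorem, it has a free resolution of
length at most $c$, for every $m$. Applying (c) to $\Ac^{*m}\in\Sph$, we find that $\Psi^mV(N_m)$
lies in degrees at least $-c$. On the other hand, by \eqref{top} the top cohomology of $\Psi^mV$ is
$V(N_m)$ in degree $md$, so that
\[
\Hom\big(V,\Psi^mV(N_m)[-md]\big)=\Hom\big(\Psi^mV,V(N_m)[-md]\big)\ne0 .
\]
Thus $md\leq c$ for all $m$, and $d=0$. Now $\Psi$ is exact on regular spherical modules, so $Q$ is
projective by \eqref{bottom}. Being graded and finitely generated, it is free. The degrees of its
generators are given by Lemma~\ref{lem:euler}.
\end{proof}

Each $\Sc_U$ is a direct summand of a sum of convolution powers of $\Ac$. Hence
$\Sc_U*V=V(Q_U)$, where $Q_U=(\Sc_U*V)^{\g[t]}$ is a free $\df$-equivariant $\z$-module of finite rank.
The associativity isomorphisms
\[
(\Sc_U*\Sc_{U'})*V\cong\Sc_U*V(Q_{U'})\cong V(Q_U\ot_\z Q_{U'})
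\]
make $U\mapsto Q_U$ a monoidal functor. It remains to identify it with the universal oper.

\subsection{The universal oper}

\begin{lemma}\label{lem:oper}
There is a $\df$-equivariant homomorphism $\varphi:\Fun\Op(D)\to\z$ such that $Q\cong\varphi^*\Ec_E$.
\end{lemma}

\begin{proof}
Since $\z$ has no elements of degree one, the operators $L_{-1},L_0,L_1$ preserve $\z_+$. They make
$Q/\z_+Q$ an $\mathfrak{sl}_2$-module, which is simple in view of its character. So a nonzero vector
$\psi\in Q$ of the lowest degree $\frac12-n$ gives a basis $\psi,\tau\psi,\dots,\tau^{2n-1}\psi$ of $Q$.
Relations \eqref{psi} therefore hold for a unique operator $\Lc$ of the form \eqref{oper} with
$u_j\in\z$ of degree $j$. They determine the action of $\df$ on $Q$ and on the $u_j$.

We only need to verify that $\Lc$ is self-adjoint. The symplectic form of $E$ gives a perfect
$\df$-invariant pairing $b$ on $Q$. By degrees, $b(\psi,\tau^j\psi)$ is zero for $j<2n-1$ and is a
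constant for $j=2n-1$. A linear form on $Q$ with these values is killed by the formal adjoint
$\Lc^*(\tau)$. Hence $\Lc^*(\tau)\psi=0$, and so $\Lc^*=\Lc$.
\end{proof}

\begin{lemma}\label{lem:iso}
For $1\leq k\leq n$, the element $u_{2k}$ is a nonzero multiple of $\Phi_{2k}$ plus monomials in the
generators of $\z$ which contain derivatives. Hence $\varphi$ is an isomorphism.
\end{lemma}

\begin{proof}
We compute in $N_\la\supset\Ac*V$. Let $\xi\in\g$ be a root vector for $\ve_1$ and set $e=[\xi,\xi]$.
The Lie algebra $\uf=\uf_\la$ is the direct sum of $\CC\,et$ and the Heisenberg subalgebra of $\g_0$ with
the centre $\CC e$. Let $\vol$ be an invariant volume form on $X_\la\cong\exp\uf$ and consider the map
\[
\iota:V^\la\to N_\la,\qquad v\mapsto\vol\ot v .
\]
Its kernel is $\uf V^\la$, because $V^\la$ is free over $\U(\uf)$. It commutes with $\z$ by (b).
It also commutes with $\tau$. Indeed, write $\gamma\in\exp\uf$ as $\gamma_0\exp(y\,et)$ with
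$\gamma_0\in G$. Then $\Ad_\gamma^{-1}\tau=\tau-y\,e$. The extra term $y\,\vol\ot ev$ vanishes in the
coinvariants, since the vector field $e$ kills the form $y\,\vol$.

By the formula for $f_\la$, the subspace of $N_\la$ of weight zero and degree $\frac12-n$ is
one-dimensional. It contains the nonzero vector $\iota(\xi1_\la)$, which we may take for $\psi$.
As $\xi$ commutes with $\tau$, the relation $\Lc(\tau)\psi=0$ means that
$\xi\,\Lc(\tau)1_\la\in\uf V^\la$. The module $V^\la$ is free over $\U(\uf\oplus\CC\xi)$, and
$[\xi,\uf]=0$. Hence $\Lc(\tau)1_\la\in(\uf\oplus\CC\xi)V^\la$. By \eqref{flow}, this gives the relation
\[
\sum_{j=0}^{2n}\big((\tau-\la t^{-1})^{2n-j}\,1\big)\,u_j\in t^{-1}\n_+[t^{-1}]\,V
\]
in $V=\U(t^{-1}\g[t^{-1}])$, where $u_0=1$ and $u_1=0$.

Take the component with $2n$ factors in the usual associated graded algebra and project it to
$\Sr(\h t^{-1})=\Sr(\h)$. We obtain $\sum_j\bar u_j\,(-\la)^{2n-j}=0$. Here $\bar u_j$ is found by
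writing $u_j$ as a polynomial in the $\tau^r\Phi_{2k}$, dropping the monomials with derivatives, and
replacing each $\Phi_{2k}$ by the restriction of its symbol to $\h$. In particular, $\bar u_j$ is
$W$-invariant. So all elements $\pm\ve_i$ are roots of the polynomial $\sum_j\bar u_j\,s^{2n-j}$, and
it equals $\prod_i(s^2-\ve_i^2)$. Since $\Phi_{2k}$ restricts to a nonzero multiple of the $k$-th
elementary symmetric polynomial in the $\ve_i^2$, the first claim follows. The second now follows from
Proposition~\ref{prop:free}, as the change of generators is triangular.
\end{proof}

We can now complete the proof of Theorem~\ref{thm:loc}. Identify $\z$ with $\Fun\Op(D)$ by $\varphi$.
The functor $U\mapsto\Ec_U$ is fully faithful. To see this, use the Drinfeld--Sokolov gauge
\cite{bd2}, in which $\Ec_U=\z\ot U$ with the derivation $\tau+f+\sum_kv_ke_k$. Here the $v_k$ are free
differential generators of $\z$, and $f,e_1,\dots,e_n$ generate the Lie algebra of $\check G$.
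Let $s\in\z\ot\Hom(U,U')$ be horizontal. If $s$ involved derivatives of the $v_k$ of maximal order
$r\geq0$, then $\tau s$ would involve the order $r+1$, unlike the other terms of the equation. So $s$
is constant, and then it is $\check G$-invariant.

Since $Q_E\cong\Ec_E$, it follows that $Q_U\cong\Ec_{\Theta(U)}$ for a monoidal endofunctor $\Theta$ of
$\Rep\check G$ with $\Theta(E)\cong E$. Rescale this isomorphism so that $\Theta$ fixes the symplectic
form $E\ot E\to\CC$, and hence also its inverse $\CC\to E\ot E$. The trace on
$\End_{\check G}(E\ot E)$ is expressed through these two maps, so it is preserved by $\Theta$. The
primitive idempotents of this algebra have the distinct nonzero traces $n(2n+1)$, $n(2n-1)-1$ and $1$,
where the second is absent for $n=1$. So $\Theta$ fixes each of them, and therefore it fixes the
transposition of the factors. By the first fundamental theorem of invariant theory, all morphisms between
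tensor powers of $E$ are linear combinations of Brauer diagrams, which are built from the three maps just
considered. Thus $\Theta$ is isomorphic to the identity as a monoidal functor. This proves
Theorem~\ref{thm:loc}.

\begin{remark}\label{rem:M}
For $\osp_{2m+1|2n}$ the critical level restricts to $m-n-\frac12$ on $\spa_{2n}$, so $\Ac$ still acts,
and Sec.~\ref{sec:euler} applies. The additional odd roots $\mu\pm\delta_j$ multiply $f_\mu$ by
\[
q^m\prod_{j=1}^m\prod_{\pm}\frac{1+e^{-\mu\pm\delta_j}}{1+q\,e^{-\mu\pm\delta_j}} .
\]
The new poles are different for different $\mu$ and cannot cancel. So for $m\geq1$ the convolution of
$\Ac$ with the vacuum module is not a finite direct sum of shifted copies of that module.
\qed
\end{remark}

\section{Metaplectic Hecke eigensheaves}\label{sec:glob}

We will use the following facts about the Hitchin system for $g\geq2$; see
\cite[Secs~2.1, 2.2 and 2.10]{bd} and \cite{gi}. The stack $\Bun$ is connected and very good, so that
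$T^*\Bun$ is an irreducible local complete intersection of dimension $2\dim\Bun$. The substack $\Nilp$
is Lagrangian, and the Hitchin base has dimension $\dim\Bun$.

\subsection{Vanishing of higher coinvariants}

Let $S$ be a smooth affine variety with a map to $Y$ whose composition with $Y\to\Bun$ is smooth.
We keep the notation $\of$ for its pull-back to $S$, and let $B$ be the algebra of functions on
$S\times_{\Bun}T^*\Bun$. The filtration by order from Sec.~\ref{sec:filt} induces a filtration on the
coinvariants.

\begin{proposition}\label{prop:van}
We have $H_i(\of;\Oc_S\ot V)=0$ for $i>0$. Moreover, $\Sigma=\gr H_0(\of;\Oc_S\ot V)$ is a finitely
generated maximal Cohen--Macaulay $B$-module of generic rank $2^{2n(g-1)}$.
\end{proposition}

\begin{proof}
Filter the Chevalley complex by giving order $2$ to $\of_0$ and order $1$ to $\of_1$. The associated graded
complex $C$ is the Chevalley complex of $\ol\of$ with coefficients in $\Oc_S\ot\gr V$. It is enough to
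prove the claims for the homology of $C$. They are local on $S$.

\medskip\noindent{\em Step 1: reduction to an exterior algebra.}
The complex $\of_0\to\Oc_S\ot\g_0\lp/\g_0\ar$ represents the tangent complex of $\Bun$. Since
$T^*\Bun$ has the expected dimension, the Koszul complex of $\of_0$ with coefficients in $\Oc_S\ot J$ is a
resolution of $B$. As $\gr V$ is free over $J$, the Hochschild--Serre spectral sequence gives
\[
H_i(C)=\Tor_i^{\Lambda\of_1}(\Oc_S,B\ot_J\gr V).
\]
Choose $m$ such that $H^1(X,(\g_1)_P(mx))$ vanishes on $S$. After shrinking $S$, the sections in $\of_1$
with a pole of order at most $m$ form a free module $\Oc_S\ot A$ with $\dim A<\infty$. It has a complement
$\of'$ which maps isomorphically onto $\Oc_S\ot\g_1\lp/t^{-m}\g_1\ar$. Up to terms with fewer odd
factors, a section of $\of_1$ acts by exterior multiplication by its polar part. Hence
$B\ot_J\gr V$ is free over $B\ot_{\Oc_S}\Lambda\of'$, and its quotient $F$ by $\of'$ is a free $B$-module of
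finite rank. The algebra $\Lambda A$ acts $B$-linearly on $F$, and
\begin{equation}\label{tor}
H_i(C)=\Tor_i^{\Lambda A}(\CC,F).
\end{equation}

\noindent{\em Step 2: the homology is bounded.}
Take a point of $S$ with values in an algebraically closed field $k$, and let
$\st=H^0(X_k,\g_P)$. This is the intersection of the fibre of $\of$ with the Taylor series. By
Lemma~\ref{lem:mackey} and the Shapiro lemma, the fibre of $C$ has no homology in degrees above the global
dimension of $\U(\ol\st)$.

This dimension is at most $\dim\st_0$; cf. \cite{bg}. Indeed, $\U(\ol\st)$ is a connected graded algebra,
so it suffices to bound $\Ext^\bullet(k,k)$. It is computed by the Koszul complex
$\Lambda(\st_0^*)\ot\Sr(\st_1^*)$ of the quadrics which are the components of $x\mapsto[x,x]$.
By \eqref{aniso} they have no nontrivial common zero, so their span contains a regular sequence of length
$l=\dim\st_1$. The quotient of $\Sr(\st_1^*)$ by this sequence has top degree $l$. The cohomology therefore
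vanishes in degrees above $l+(\dim\st_0-l)$.

Now $\dim\st_0$ is bounded on $S$ by a constant $c$. Since $C$ consists of flat $\Oc_S$-modules, it
follows that $H_i(C)=0$ for $i>c$. For otherwise, take an ideal $I$ maximal among those for which $C/IC$ has
homology above $c$. It is prime, and every function outside $I$ acts invertibly on this homology. This
contradicts the bound at the generic point of $I$.

\medskip\noindent{\em Step 3: freeness.}
By \eqref{tor}, the module $F$ has finite flat dimension over the local Artinian self-injective algebra
$\Lambda A$. So it is free over $\Lambda A$, and $H_i(C)=0$ for all $i>0$. Furthermore, multiplication by
the top exterior power of $A$ identifies $\Sigma=F/AF$ with the invariants of $A$ in $F$, and we have
the exact sequence of $B$-modules
\[
0\to\Sigma\to F\to F\ot A^*\to F\ot\Sr^2A^*\to\cdots .
\]
Since $B$ is Cohen--Macaulay, the depth lemma shows that $\Sigma$ is maximal Cohen--Macaulay.

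The bundles with $H^0(X,(\g_1)_P)=0$ form a nonempty open substack of $\Bun$, whose preimage in
$T^*\Bun$ is dense. Over it we can take $A=0$ and $\of'=\of_1$ in Step~1. Then $\Sigma$ is locally free of the same
rank as the exterior algebra of $H^1(X,(\g_1)_P)$, and this space has dimension $2n(g-1)$.
\end{proof}

The Chevalley complex on $Y$ is equivariant for the structure group of $Y\to X\times\Bun$. So the
proposition also gives $H_i(\of;\Oc_Y\ot V)=0$ for $i>0$.

\subsection{Characteristic cycle}\label{sec:cc}

We first define the action of $R$, as in \cite[Secs~2.8 and 3.3]{bd}. By Theorem~\ref{thm:loc},
the algebra $\z$ gives rise to the $D_X$-algebra $\z_X$ of functions on jets of opers. Its action on $V$
gives a horizontal homomorphism $\z_X\to\Oc_X\ot\End\Dc$ over any quasi-compact open substack of $\Bun$.
Taylor expansion at a point $x$ shows that its values at all points lie in the image of the fibre
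$\z_x$, which is commutative. A horizontal homomorphism from $\z_X$ to a constant commutative
algebra is a family of global opers. So the action factors through the surjection $\z_X\to\Oc_X\ot R$.

Now fix $x$ and $t$, and take $S$ as above over this choice. Choose Taylor coefficients at $x$ which form a
system of linear coordinates $h_1,\dots,h_N$ on $\bigoplus_kH^0(X,\Omega^{2k})$. Let $r_1,\dots,r_N$ be the same
Taylor coefficients of $u_2,u_4,\dots,u_{2n}$. They freely generate $R$, because the possible values of
$u_{2k}$, for given preceding coefficients, form a torsor over $H^0(X,\Omega^{2k})$. By
Lemma~\ref{lem:iso}, the symbol of $r_j$ acts on $\Sigma$ as a nonzero multiple of the Hitchin
Hamiltonian $h_j$.

The homogeneous elements $h_1,\dots,h_N\in B$ cut out a subscheme of codimension $N$. By
Proposition~\ref{prop:van}, they form a regular sequence on $\Sigma$, and so $\Sigma$ is free over
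$\CC[h_1,\dots,h_N]$. Lifting a homogeneous basis, we see that the sections of $\Dc$ over $S$ form a free
$R$-module, and that
\[
\gr\Dc_\chi=\Sigma/(h)\Sigma,\qquad(h)=(h_1,\dots,h_N).
\]
The terms of even order form a good filtration in the usual sense, whose graded module has the same
cycle. So $\Dc_\chi$ is coherent with the singular support in $\Nilp$, and it is holonomic. Localise at a
generic point of $\Nilp$. The length of a maximal Cohen--Macaulay module modulo a system of parameters
is its Hilbert--Samuel multiplicity, which is proportional to its generic rank. Hence
\[
{\rm length}\ \Sigma/(h)\Sigma=2^{2n(g-1)}\ {\rm length}\ B/(h).
\]
This proves the flatness and part (i) of Theorem~\ref{thm:glob}.

\subsection{Hecke property}

\begin{proposition}\label{prop:hecke}
There are $\z_X$-linear isomorphisms ${\rm H}_U(\Loc V)\cong\Loc(\Sc_U*V)$, natural in $U$ and compatible with
convolution.
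\end{proposition}

\begin{proof}
The sheaf $\of$ on $Y$ acts on $\Oc_Y\boxtimes\wt V$ through the horizontal action of $\wh\g$ on $\wt V$.
Consider the Chevalley complex $C_\bullet(\of;\Oc_Y\boxtimes\wt V)$ on $Y\times\Gr$. Its differentials are
horizontal along $\Gr$. Since $\of_{y\gamma}=\Ad_\gamma^{-1}\of_y$, its lift to $Y\times G\lp$ is the
pull-back of $C_\bullet(\of;\Oc_Y\ot V)$ along the action map. The automorphism
$(y,\gamma)\mapsto(y\gamma,\gamma)$ turns the action map into a projection. Hence, by
Proposition~\ref{prop:van}, the complex
\begin{equation}\label{res}
\Sc_U\ot C_\bullet(\of;\Oc_Y\boxtimes\wt V)
\end{equation}
is a resolution of $\Sc_U\ot a^*\Loc V$.

The de Rham direct image $\pr_*$ has finite amplitude on the support of $\Sc_U$, and it commutes with
tensoring by flat $\Oc_Y$-modules. By Theorem~\ref{thm:loc}, it takes each term of \eqref{res} to a
single sheaf, and the resulting complex is $C_\bullet\big(\of;\Oc_Y\ot(\Sc_U*V)\big)$. The $\wh\g$-module
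$\Sc_U*V$ is a finite direct sum of copies of $V$. So, by Proposition~\ref{prop:van} again, this complex is a
resolution of $\Loc(\Sc_U*V)$. This gives the isomorphism of $\Oc_Y$-modules.

It is induced by the natural surjection $\Oc_Y\boxtimes\wt V\to a^*\Loc V$, which commutes with $\z$
and with $\df\ltimes\wh\g_0$. So it is a $\z$-linear isomorphism of twisted $D$-modules. It descends to
$X\times\Bun$, since the structure group of $Y$ is connected. Naturality is clear from the construction.
For a product $\Sc_U*\Sc_{U'}$, both the direct and the iterated isomorphism are induced by the pull-back of the same
surjection to $Y\times(G\lp\times^K\Gr)$, and so they coincide.
\end{proof}

Let $\Ec_{U,X}$ be the $\Oc_X\ot R$-module with connection associated with $U$ and the universal oper on $X$.
Proposition~\ref{prop:hecke} and Theorem~\ref{thm:loc} give $R$-linear isomorphisms
\[
{\rm H}_U(\Oc_X\boxtimes\Dc)\cong\Loc(\Ec_U\ot_\z V)\cong\Ec_{U,X}\ot_R\Dc ,
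\]
natural in $U$ and compatible with tensor products. Tensor them with the Koszul resolution of the
$R$-module $\CC_\chi$. As $\Dc$ is flat over $R$, we obtain
\[
{\rm H}_U(\Oc_X\boxtimes\Dc_\chi)\cong U_\chi\boxtimes\Dc_\chi
\]
with the same compatibilities. This completes the proof of Theorem~\ref{thm:glob}.

\end{document}
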